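\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathcal V}
\newcommand{\G}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=3pt,topsep=5pt}

\title{The abundance of rare distances in planar point sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A distance determined by $n$ points in the plane is rare if it occurs at most $n$ times. The diameter is always rare, and Erd\H{o}s and Pach asked whether other rare distances must exist. We prove that, for all sufficiently large $n$, at least $n^2/(\log n)^C$ pairs of points are at a rare distance, where $C$ is an absolute constant. Hence there are at least $n/(\log n)^C$ rare distances. Both bounds are optimal apart from the value of $C$. If few pairs carry distances of low multiplicity, discarding them leaves a large core in nearly convex position. Linear relations among squared distances force a substantial part of this core onto a circle. The remaining points are then located by their distances to that circle, and they cannot repeat its chord lengths often enough.
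\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

How often a distance can occur among $n$ points in the plane depends on which distance is considered. Hopf and Pannwitz \cite{HP} proved that the largest one occurs at most $n$ times. An average distance can be more frequent: Erd\H{o}s \cite{E46} observed that a square grid determines only $O(n/\sqrt{\log n})$ distances, and Guth and Katz \cite{GK} showed that every set determines at least $cn/\log n$. We ask how many distances are obliged to satisfy the same bound as the diameter.

\begin{definition}\label{def:rare}
Let $P\subset\R^2$ have $n$ points. The \emph{multiplicity} of a distance determined by $P$ is the number of unordered pairs of points at that distance. The distance is \emph{rare} if its multiplicity is at most $n$, and \emph{frequent} otherwise. A pair of distinct points is called rare or frequent according to its distance.
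\end{definition}

Erd\H{o}s \cite{E84} conjectured that every set of $n\ge5$ points has a rare distance besides the diameter. The rhombus formed by two equilateral triangles shows that this fails for $n=4$. Erd\H{o}s and Pach returned to the conjecture in \cite{EP}, where they also considered the sum of the multiplicities of the rare distances. Problem~132 in the collection \cite{Bloom} asks whether two rare distances always exist and whether their number tends to infinity with $n$. It also raises the possibility that there are always $n^{1-o(1)}$ of them.

Erd\H{o}s and Fishburn \cite{EF} found a second rare distance for $n=5,6$. Clemen, Dumitrescu, and Liu \cite{CDL} did so for sets in convex position and for sets whose first two convex layers are small. The natural candidates fail in general. Vesztergombi \cite{V} showed that the second largest distance can occur about $3n/2$ times, and in an example from \cite{CDL} the second largest and the smallest distance are both frequent. We know of no published result giving two rare distances in every large set.

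We prove the bound $n^{1-o(1)}$ for arbitrary sets, in a stronger form that counts pairs.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all sufficiently large $n$, every set of $n$ points in the plane has at least $n^2/(\log n)^C$ rare pairs. In particular, it has at least $n/(\log n)^C$ rare distances.
\end{theorem}

The grid has $O(n/\sqrt{\log n})$ rare distances and hence $O(n^2/\sqrt{\log n})$ rare pairs. Thus the two minima are $n/(\log n)^{\Theta(1)}$ and $n^2/(\log n)^{\Theta(1)}$. The proof gives $C=4001$, a value we have not tried to reduce. The theorem answers the questions above for large $n$. It does not decide whether a second rare distance exists for every $n\ge7$.

The threshold $n$ cannot be lowered, since every distance of a regular polygon with an odd number $n$ of vertices has multiplicity exactly $n$. Our second result shows that circles are responsible for all examples of this kind.

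\begin{theorem}\label{thm:structure}
Let $n$ be sufficiently large, let $K\ge\log n$, and let $P\subset\R^2$ have $n$ points. Then at least one of the following holds.
\begin{enumerate}
\item At least $n^2/K^{2000}$ pairs of $P$ are at distances of multiplicity at most $n/K$.
\item Some circle contains at least $n/K^{2000}$ points of $P$.
\end{enumerate}
\end{theorem}

The idea of discarding pairs of low multiplicity comes from Wang's exclusion of nine-point crescent configurations \cite{Wang}, which our proof resembles in outline. Wang discards the few pairs of low multiplicity to obtain a core with few distances, determines the core from low-rank relations among its squared distances, and recovers the other points from their distances to the core. There the core has six points and is classified by computer. Here it has $n^{1-o(1)}$ points, and each of the three steps requires a different argument.

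First, we consider the largest distances of high multiplicity. After the low pairs and some further pairs are discarded, every remaining endpoint can be cut off from most of the others by a line. We call the resulting set a \emph{shallow core}. Second, a shallow core contains a chain of blocks along which distances are monotone. This produces so many equalities between distances that the associated vectors in $\R^6$ must crowd into subspaces of dimension three. Almost all these subspaces represent isometries, and the isometries reveal a circle. Third, almost all other points lie on a few concentric circles, whose distances seldom coincide with a chord length of the first circle.

The translation of equal distances into intersecting lines is due to Elekes and Sharir \cite{ES} and Guth and Katz \cite{GK}. Its restriction to nearby points follows the proximity method of Solymosi and Zahl \cite{SZ}. The passage from isometries to a circle follows Mansfield and Passant \cite{MP}. The closest results to our second step are theirs, on sets with few congruence classes of triangles, and the subcubic energy bound of Pham and Shen \cite{PS} for isosceles-free sets in shrinking annuli. The third step is related to the work of Sheffer, Zahl, and de Zeeuw \cite{SZZ} on sets with a heavy circle.

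Section~\ref{sec:subspaces} supplies the counting lemmas, Section~\ref{sec:cores} constructs the core, Section~\ref{sec:circle} proves Theorem~\ref{thm:structure}, and Section~\ref{sec:completion} deduces Theorem~\ref{thm:main}. We write $X\ll Y$ for $X=O(Y)$. All implied constants are absolute, and \emph{large} means larger than an absolute constant.

\section{Distance equalities and three-dimensional subspaces}\label{sec:subspaces}

We use three estimates of Guth and Katz \cite[Theorems~1.2 and~4.5, Proposition~2.5]{GK}. A \emph{regulus} is a smooth doubly ruled quadric surface.

\begin{theorem}[Guth--Katz]\label{thm:GK}\leavevmode
\begin{enumerate}
\item If a set of at most $B^2$ lines in $\R^3$ has at most $2B$ lines in any plane or regulus, then $O(B^3)$ points lie on two or more of the lines.
\item If a set of $L$ lines in $\R^3$ has at most $M$ lines in any plane, and $r\ge3$, then $O(L^{3/2}r^{-2}+LMr^{-3}+Lr^{-1})$ points lie on $r$ or more of the lines.
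\item If $U\subset\R^2$ has at most $m$ points and $r\ge2$, then $O(m^3r^{-2})$ orientation-preserving isometries $g$ satisfy $|U\cap gU|\ge r$.
\end{enumerate}
\end{theorem}

\subsection{Pair vectors}

To points $p,p'\in\R^2$ associate the \emph{pair vector}
\[
 v(p,p')=\bigl(1,\;p,\;p',\;|p|^2-|p'|^2\bigr)\in\R\times\R^2\times\R^2\times\R=\R^6 .
\]
We call $p$ its \emph{first point} and $p'$ its \emph{second point}. Equip $\R^6$ with the symmetric bilinear form
\[
 \bigl\langle(\xi,x,y,\eta),(\xi',x',y',\eta')\bigr\rangle
 =\xi\eta'+\xi'\eta-2x\cdot x'+2y\cdot y'.
\]
Expansion gives
\begin{equation}\label{eq:orthogonal}
 \langle v(p,p'),v(q,q')\rangle=|p-q|^2-|p'-q'|^2 .
\end{equation}
Thus pair vectors are null, and orthogonality expresses an equality of two distances.

\begin{lemma}\label{lem:three}
Suppose that a three-dimensional subspace $W$ contains $v(p,q_i)$ for three distinct points $q_1,q_2,q_3$. Then every pair vector in $W$ has the form $v(p,q)$, with $q$ on the line or circle through $q_1,q_2,q_3$. The same holds with first and second points exchanged.
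\end{lemma}
\begin{proof}
The points $(q_i,|q_i|^2)$ lie on a paraboloid and so are not collinear. The three pair vectors are therefore a basis of $W$, and any pair vector in $W$ is an affine combination of them. Its first point is $p$. If its second point is $q$, then $(q,|q|^2)$ lies in the plane through the three lifted points. The section of the paraboloid by this plane projects to the stated line or circle. The other assertion is symmetric.
\end{proof}

\begin{lemma}\label{lem:count}
Let $2\le B\le M$, and let $\V$ be a set of at most $B^2$ pair vectors. Suppose that every three-dimensional subspace contains at most $M$ members of $\V$, and that at most $J$ such subspaces contain more than $B$. For every $k\ge3$, the number of orthogonal pairs of distinct members of $\V$ is
\[
 O\bigl(k^2B^3+k^2JM^2+B^2M/k+B^3\log B\bigr).
\]
\end{lemma}
\begin{proof}
The form has signature $(3,3)$, so it is linearly equivalent to the Pl\"ucker form. By the Klein correspondence, the members of $\V$ represent distinct lines in real projective three-space, and two lines meet exactly when their vectors are orthogonal. Choose an affine chart containing all the intersection points and meeting all the lines.

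The lines through a point, the lines in a plane, and the lines in one ruling of a regulus each span a three-dimensional subspace. Different points, planes, and rulings give different subspaces. Hence a point or plane is incident with at most $M$ of our lines, and a regulus contains at most $2M$.

As long as some plane contains more than $B$ remaining lines, or some regulus contains more than $2B$, remove the lines in that surface. There are at most $\min(B,J)$ steps. Lines removed at the same step determine $O(JM^2)$ intersection points in total. A line surviving a step meets the surface of that step in at most two points, which accounts for $O(B^3)$ further intersection points. The lines left at the end determine $O(B^3)$ points by Theorem~\ref{thm:GK}(i). Consequently, the points on fewer than $k$ lines contribute $O(k^2B^3+k^2JM^2)$ intersecting pairs.

For $r=k,2k,4k,\ldots$ with $r\le B$, Theorem~\ref{thm:GK}(ii) shows that the points on between $r$ and $2r$ lines contribute $O(B^3+B^2M/r+B^2r)$ pairs. The sum over $r$ is $O(B^3\log B+B^2M/k)$. Finally, at most $J$ points lie on more than $B$ lines, and they contribute at most $JM^2$ pairs.
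\end{proof}

\subsection{Dense bipartite graphs with few distances}

The next lemma is a form of Mathialagan's bipartite distance bound \cite{Mat} that permits half of the pairs to be discarded.

\begin{lemma}\label{lem:bipartite}
Let $X,Y\subset\R^2$ satisfy $8\le|X|,|Y|\le n$, and let $T$ be a finite set of positive numbers. If $|a-b|\in T$ for at least half of the pairs $(a,b)\in X\times Y$, then
\[
 |X|\,|Y|\ll|T|^2\log^2n .
\]
\end{lemma}
\begin{proof}
Write $x=|X|$ and $y=|Y|$, assume $x\le y$, and put $B=2\sqrt{xy}$. Successively remove from $Y$ the points on any line or circle that contains more than $B$ remaining points. At most $y/B$ curves are used; let $Y'$ be what remains. A point of $X$ other than the center of a given curve has each distance to at most two points of that curve. The centers account for at most $y$ further pairs. So the removed points belong to at most
\[
 2|T|xy/B+y\le|T|\sqrt{xy}+xy/8
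\]
pairs with distance in $T$. If $|T|\sqrt{xy}\ge xy/8$, we are done. Otherwise at least $xy/4$ pairs in $X\times Y'$ have distance in $T$. By Cauchy--Schwarz, at least $(xy)^2/(16|T|)$ quadruples with $a,a'\in X$ and $b,b'\in Y'$ satisfy $|a-b|=|a'-b'|>0$. Each is determined by the two distinct vectors $v(a,b')$ and $v(b,a')$, which are orthogonal by \eqref{eq:orthogonal}.

Let $\V$ consist of all $v(a,b)$ and $v(b,a)$ with $a\in X$ and $b\in Y'$. Consider the vectors of the first kind in a three-dimensional subspace. If no three share their first point, there are at most $2x\le B$ of them. If three do, there are at most $B$ by Lemma~\ref{lem:three} and the choice of $Y'$. The same bound holds for the second kind. Apply Lemma~\ref{lem:count} with $2B$ in place of both $B$ and $M$, with $J=0$, and with $k=3$. It gives $(xy)^2/|T|\ll(xy)^{3/2}\log n$.
\end{proof}

\section{Shallow cores}\label{sec:cores}

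\begin{definition}\label{def:shallow}
A finite set $S\subset\R^2$ is \emph{$h$-shallow} if, for every $p\in S$, there is a unit vector $\nu_p$ such that the closed halfplane
\[
 \{x:(x-p)\cdot\nu_p\ge0\}
\]
contains at most $h$ points of $S$.
\end{definition}

The $1$-shallow sets are the sets in convex position. Every subset of an $h$-shallow set is $h$-shallow, with the same vectors $\nu_p$.

\begin{lemma}\label{lem:shallow}
Let $S$ be $h$-shallow.
\begin{enumerate}
\item Every line contains at most $2h$ points of $S$.
\item If all the vectors $\nu_p$ lie in one closed quadrant, then $a+d=b+c$ has at most $8h|S|^2$ solutions in $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
The halfplane at $p$ contains one of the two rays from $p$ on any line through $p$. Hence $p$ is among the first $h$ or the last $h$ points of $S$ on that line, proving (i).

For (ii), regard a solution as a possibly degenerate parallelogram with $b=a+w$ and $c=a+w'$. Suppose that no vertex has an adjacent vertex in its halfplane. Then the signs of $(\nu_p\cdot w,\nu_p\cdot w')$ at $p=a,b,c,d$ are $(-,-)$, $(+,-)$, $(-,+)$, and $(+,+)$. This is impossible, because along a quarter of the unit circle each of the two linear functions changes sign at most once. So some vertex has an adjacent vertex in its halfplane. There are eight choices for their positions, at most $h|S|$ choices for these two points, and $|S|$ choices for a third vertex. The fourth is then determined.
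\end{proof}

Given an $n$-point set $P$ and a parameter $K$, call a distance \emph{low} if its multiplicity is at most $n/K$, and \emph{high} otherwise. We use the same words for the pairs at that distance.

\begin{proposition}\label{prop:core}
Let $n$ be large, let $K\ge\log n$, and let $t$ be an integer with $K^2\le t\le n/K^3$. If $P$ has at most $tn/K^2$ low pairs, then it has a $tK^4$-shallow subset with at least $n/K^8$ points.
\end{proposition}
\begin{proof}
At least half of the pairs in $P\times P$ are high. By Lemma~\ref{lem:bipartite}, there are $\gg n/\log n$ high distances, and hence at least $t$. Let $T$ consist of the $t$ largest, and let $G$ be the graph on $P$ whose edges are the pairs with distance in $T$. Its number of edges satisfies $e(G)\ge tn/K$. Every pair at distance at least $\min T$ is either low or an edge of $G$.

\smallskip\noindent\emph{Discarding edges.}
Let $\lambda(p)$ be the number of low pairs containing $p$. Call $p$ \emph{admissible} if
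\[
 \deg p\ge\frac{t}{4K},\qquad \lambda(p)\le\frac{\deg p}{1000}.
\]
The degrees of the other vertices sum to at most $tn/(4K)+2000\,tn/K^2\le e(G)/2$.

At an admissible vertex $p$, divide the edges $pq$ into four classes according to the quadrant containing $p-q$. Order each class counterclockwise by the direction of $p-q$, breaking ties arbitrarily. Put $j_p=\lfloor(\deg p)/64\rfloor$, and mark the first $j_p$ and the last $j_p$ edges of each class, or the whole class if it is smaller. At most $e(G)/4$ edges are marked in all. Thus at least $e(G)/4$ edges are unmarked and have two admissible ends. We call them \emph{retained}.

\smallskip\noindent\emph{The halfplane beyond a retained edge.}
Let $V_i$ be the set of admissible vertices with degree in $[2^i,2^{i+1})$, and put
\[
 h=tK^4,\qquad \Pi(p,q)=\{x:(x-p)\cdot(p-q)\ge0\}.
\]
We claim that
\begin{equation}\label{eq:beyond}
 |V_i\cap\Pi(p,q)|\le h\qquad\text{if $pq$ is retained and $p\in V_i$.}
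\end{equation}
The ray from $p$ in direction $p-q$ divides $\Pi(p,q)$ into two closed quadrants. Let $X$ be the set of points of $V_i$ in the more populous one. By symmetry, assume that this quadrant lies counterclockwise from the ray. Let $Y$ consist of the other ends of the last $j_p$ edges in the class of $pq$ at $p$.

For $x\in X$ and $q'\in Y$, both $x-p$ and $p-q'$ lie in the quarter turn counterclockwise from $p-q$. Their inner product is nonnegative, so
\[
 |x-q'|\ge|p-q'|\ge\min T .
\]
Moreover, $\lambda(x)\le(\deg p)/500\le j_p/2$. Hence at least half of the pairs in $X\times Y$ have distance in $T$. Since $|Y|=j_p\gg t/K\ge K$, Lemma~\ref{lem:bipartite} applies unless $|X|<8$. In either case $|X|\ll tK\log^2n\le tK^3$, which proves \eqref{eq:beyond} for large $n$.

\smallskip\noindent\emph{Counting the endpoints.}
There are $O(\log n)$ nonempty sets $V_i$. We may therefore choose $i,j$, possibly equal, and a set $\mathcal E$ of $\gg tn/K^3$ ordered pairs $(p,q)\in V_i\times V_j$ that are retained edges. Let $S_1$ and $S_2$ be the sets of first and second entries of these pairs. Both are $h$-shallow by \eqref{eq:beyond}.

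We bound $|\mathcal E|$ by the sampling argument of Clarkson and Shor \cite{CS}. Form $R_1\subset S_1$ and $R_2\subset S_2$ by including each point with probability $1/h$, all choices being independent. Call $(p,q)\in\mathcal E$ \emph{exposed} if $R_1\cap\Pi(p,q)=\{p\}$ and $R_2\cap\Pi(q,p)=\{q\}$. By \eqref{eq:beyond}, this has probability at least
\[
 h^{-2}(1-1/h)^{2h-2}\ge1/(9h^2).
\]
For an exposed pair, one linear function has its unique maximum on $R_1$ at $p$ and its unique minimum on $R_2$ at $q$. As the gradient of a linear function makes a full turn, the maximizer changes at most $|R_1|$ times and the minimizer at most $|R_2|$ times. So at most $|R_1|+|R_2|$ pairs are exposed. Taking expectations gives
\[
 |\mathcal E|\le9h\bigl(|S_1|+|S_2|\bigr).
\]
The larger of $S_1,S_2$ has $\gg n/K^7$ points, and hence at least $n/K^8$.
\end{proof}

\section{A circular core must occur}\label{sec:circle}

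\begin{proposition}\label{prop:circle}
Let $m$ be large, let $\log m\le\Lambda\le m^{1/200}$, and put $h=m/\Lambda^{200}$. Let $S$ be an $h$-shallow set of $m$ points. Suppose that a set $D$ of at most $\Lambda m$ numbers contains the distances of all but at most $m^2/10^4$ pairs of $S$. Then some circle contains at least $h$ points of $S$.
\end{proposition}

Until the proposition is proved, assume its hypotheses and suppose that every circle contains fewer than $h$ points of $S$. By Lemma~\ref{lem:shallow}(i), every line or circle then contains at most $2h$ points of $S$. Put
\[
 B=\frac m{\Lambda^6},\qquad s=\lceil\Lambda^{12}\rceil,\qquad
 b=\Bigl\lfloor\frac m{32s}\Bigr\rfloor .
\]
Since $\Lambda$ is large, we have $4h<B$, $b\ge8h$, and $sb\ge m/64$.

\subsection{Monotone blocks}

\begin{lemma}\label{lem:blocks}
In suitable orthonormal coordinates, $S$ has disjoint subsets $Q_1,\ldots,Q_{2s}$ of size $b$ with the following properties. If $i<j$, then each point of $Q_j$ exceeds each point of $Q_i$ in both coordinates. The vectors $\nu_p$, for $p$ in the union of these sets, lie in one closed quadrant.
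\end{lemma}
\begin{proof}
Choose axes so that no two points of $S$ share a coordinate. After rotating through a multiple of $\pi/2$, there is a set $S'$ of at least $m/4$ points whose vectors $\nu_p$ lie in the closed upper left quadrant. Each $p\in S'$ has at most $h$ points of $S'$ above it and to its left.

Let $\rho_1(p)$ and $\rho_2(p)$ be the ranks of $p$ in $S'$ by first and second coordinate. The difference $\rho_1(p)-\rho_2(p)$ is the number of points to the upper left of $p$ minus the number to its lower right. These differences are at most $h$ and sum to zero, so their absolute values sum to at most $2h|S'|$; compare \cite{DG}. Therefore at least $m/8\ge4sb$ points satisfy $|\rho_1(p)-\rho_2(p)|\le4h$.

Order these points by $\rho_1$, form $4s$ consecutive groups of size $b$, and keep every other group. For points in different kept groups, the values of $\rho_1$ differ by more than $b\ge8h$. Their values of $\rho_2$ are thus in the same order.
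\end{proof}

Let $U=Q_1\cup\cdots\cup Q_{2s}$, and define
\[
 \V=\{v(p,p'):p,p'\in Q_i\text{ for some }i\}.
\]
Then $|\V|=2sb^2\le m^2/s\le B^2$.

\begin{lemma}\label{lem:many}
There are $\gg m^3/\Lambda^{13}$ orthogonal pairs of distinct members of $\V$.
\end{lemma}
\begin{proof}
For $1\le i,j\le s$, write $X_i=Q_{s+1-i}$ and $Y_j=Q_{s+j}$. Every distance between $X_i$ and $Y_j$ is smaller than every distance between $X_{i+1}$ and $Y_{j+1}$, since both coordinate differences increase. Thus, for each value of $i-j$, a given distance occurs in at most one product $X_i\times Y_j$. Altogether it occurs in fewer than $2s$ products.

These products contain $(sb)^2\ge m^2/4096$ pairs, at least half of which have distance in $D$. Classify the latter pairs by $i$, $j$, and their distance. There are at most $2s\Lambda m$ nonempty classes. By Cauchy--Schwarz, there are $\gg m^4/(s\Lambda m)\gg m^3/\Lambda^{13}$ ways to choose $(x,y)$ and $(x',y')$ from the same class. Each choice gives a different orthogonal pair $v(x,x'),v(y,y')$ in $\V$.
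\end{proof}

\subsection{Subspaces containing many pair vectors}

For an isometry $g$, put $r(g)=|U\cap gU|$. The exceptional subspaces in the next lemma come from the affine correspondences between confocal conics in Ivory's classical theorem.

\begin{lemma}\label{lem:classification}
Every three-dimensional subspace contains at most $m$ members of $\V$. Apart from $O(\Lambda^{12})$ exceptions, the subspaces containing more than $B$ members correspond injectively to isometries $g$ with $r(g)>B$.
\end{lemma}
\begin{proof}
Let $W$ be a three-dimensional subspace containing more than $B$ members. By Lemma~\ref{lem:three}, no three of them share a first point or a second point. There are consequently more than $B/2>2h$ distinct first points, so these are not collinear. The same is true of the second points.

The projection of $W$ to the first three coordinates is therefore bijective. Hence there are affine maps $g:\R^2\to\R^2$ and $\ell:\R^2\to\R$ such that $W$ is spanned by the vectors $(1,x,g(x),\ell(x))$. The map $g$ is invertible because the second points are not collinear. A member of $\V\cap W$ is determined by its first point, which gives the bound $m$. Each of the more than $B$ first points is a zero of
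\[
 F(x)=|x|^2-|g(x)|^2-\ell(x).
\]
If $F$ vanishes identically, the linear part of $g$ is orthogonal. Then $g$ is an isometry with $r(g)>B$, and it determines $\ell$ and $W$.

Suppose that $F\ne0$. Its zero set $\Gamma$ contains more than $4h$ points of $U$, so it is neither a circle nor a subset of two lines. Thus $\Gamma$ is a nondegenerate conic other than a circle. So is $\Gamma'=g(\Gamma)$, which also contains more than $B$ points of $U$. Two distinct nondegenerate conics share at most four points. If $j=\lceil2m/B\rceil$ of them each contained more than $B$ points of $U$, they would cover at least $jB-2j^2>m$ points. There are therefore $O(\Lambda^{12})$ possibilities for $(\Gamma,\Gamma')$.

It remains to show that each possibility arises from at most four subspaces. Choose orthonormal coordinates in which $\Gamma$ has the equation
\[
 \frac{x_1^2}{\alpha}+\frac{x_2^2}{\beta}=1\quad(\alpha\ne\beta)
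 \qquad\text{or}\qquad x_2^2=\gamma x_1\quad(\gamma>0).
\]
Let $L$ be the linear part of $g$. The quadratic part of $F$ has matrix $I-L^{\mathsf T}L$ and is a multiple, by some $\tau$, of the quadratic part of this equation. Hence $g$ is an isometry composed with the diagonal map
\[
 \operatorname{diag}\bigl(\sqrt{1-\tau/\alpha},\sqrt{1-\tau/\beta}\bigr)
 \qquad\text{or}\qquad
 \operatorname{diag}\bigl(1,\sqrt{1-\tau}\bigr),
\]
respectively. It follows that $\Gamma'$ is congruent to
\[
 \frac{x_1^2}{\alpha-\tau}+\frac{x_2^2}{\beta-\tau}=1
 \qquad\text{or}\qquad x_2^2=(1-\tau)\gamma x_1 .
\]
In the first case $\Gamma'$ determines $\alpha+\beta-2\tau$, and in the second it determines $(1-\tau)\gamma$. Thus it determines $\tau$. Since $\Gamma'$ has at most four symmetries, there are at most four choices of $g$. Finally, $\ell$ is determined by its values $|x|^2-|g(x)|^2$ on $\Gamma$.
\end{proof}

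Let $J$ be the number of three-dimensional subspaces containing more than $B$ members of $\V$. Apply Lemma~\ref{lem:count} with $M=m$ and $k=\Lambda^2$. Together with Lemma~\ref{lem:many}, it gives
\[
 \frac{m^3}{\Lambda^{13}}\ll\frac{m^3}{\Lambda^{14}}+\Lambda^4Jm^2 .
\]
So $J\gg m/\Lambda^{17}$. By Lemma~\ref{lem:classification}, there is a set $\G$ of isometries, all with the same orientation, such that
\begin{equation}\label{eq:motions}
 |\G|\ge m/\Lambda^{18},\qquad r(g)>B\quad(g\in\G).
\end{equation}

\subsection{From isometries to a circle}

We use the following case of \cite[Theorem~2.1]{PRRW}.

\begin{theorem}[Petridis, Roche-Newton, Rudnev, and Warren]\label{thm:affine}
Let $\G$ be a finite set of maps $z\mapsto\alpha z+\beta$ of $\C$, with $\alpha\ne0$, viewed as points $(\alpha,\beta)\in\C^2$. Let $M$ be the largest number of these points on a complex line. Then $g_1^{-1}g_2=g_3^{-1}g_4$ has $O(M^{1/2}|\G|^{5/2})$ solutions in $\G$.
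\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:circle}]
For every $\cH\subset\G$, Cauchy--Schwarz and \eqref{eq:motions} give
\begin{equation}\label{eq:overlap}
 \sum_{g,g'\in\cH}r(g^{-1}g')
 \ge\sum_{x\in U}\bigl|\{g\in\cH:x\in gU\}\bigr|^2
 \ge\frac{|\cH|^2B^2}{m}=\frac{|\cH|^2m}{\Lambda^{12}}.
\end{equation}
If the members of $\G$ reverse orientation, compose them all on the left with one reflection. This leaves each $g^{-1}g'$ unchanged, so the inequality between the outer terms of \eqref{eq:overlap} persists. Identifying $\R^2$ with $\C$, we may now write each member as $z\mapsto\alpha z+\beta$ with $|\alpha|=1$.

Since $r\le m$, at least $|\G|^2/(2\Lambda^{12})$ pairs satisfy $r(g^{-1}g')\ge m/(2\Lambda^{12})$. For these pairs, $g^{-1}g'$ takes $O(m\Lambda^{24})$ values by Theorem~\ref{thm:GK}(iii). Hence $g_1^{-1}g_2=g_3^{-1}g_4$ has $\gg|\G|^4/(m\Lambda^{48})$ solutions. Theorem~\ref{thm:affine} supplies a subset $\cH$ of $\G$ on a complex line with
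\begin{equation}\label{eq:coset}
 |\cH|\gg\frac{|\G|^3}{m^2\Lambda^{96}}\ge\frac m{\Lambda^{150}}.
\end{equation}
By \eqref{eq:overlap}, we can fix $g\in\cH$ such that the distinct maps $g^{-1}g'$, $g'\in\cH$, satisfy
\begin{equation}\label{eq:fixed}
 \sum_{g'\in\cH}r(g^{-1}g')\ge|\cH|\,m/\Lambda^{12}.
\end{equation}

If $\alpha$ is constant on the line, these maps are translations. By Cauchy--Schwarz, the squares of the terms in \eqref{eq:fixed} sum to at least $|\cH|m^2/\Lambda^{24}\gg m^3/\Lambda^{174}$. This sum is at most the number of solutions of $a+d=b+c$ in $U$, which is at most $8m^3/\Lambda^{200}$ by Lemmas~\ref{lem:blocks} and~\ref{lem:shallow}(ii). This is a contradiction.

Otherwise the line has an equation $\alpha z_0+\beta=z_1$, and the maps $g^{-1}g'$ are rotations about $z_0$. A point of $U\setminus\{z_0\}$ is carried into $U$ by fewer than $h$ such rotations, since every circle contains fewer than $h$ points of $U$. The left side of \eqref{eq:fixed} is therefore at most $|\cH|+mh$. This gives $|\cH|\ll m/\Lambda^{188}$, contrary to \eqref{eq:coset}.
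\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
If $K^{2000}>n$, then (ii) is trivial. Assume that $K^{2000}\le n$ and that (i) fails. Put
\[
 t=\lfloor n/K^{1900}\rfloor,\qquad m=\lceil n/K^8\rceil,\qquad\Lambda=K^9 .
\]
Then $K^2\le t\le n/K^3$, and there are fewer than $n^2/K^{2000}\le tn/K^2$ low pairs. Proposition~\ref{prop:core} gives a $tK^4$-shallow set $S\subset P$ with $m$ points.

We have $\log m\le\Lambda\le m^{1/200}$ and $tK^4\le m/\Lambda^{200}$. There are at most $Kn/2\le\Lambda m$ high distances, and fewer than $m^2/10^4$ low pairs. Proposition~\ref{prop:circle}, with $D$ the set of high distances, gives a circle containing at least $m/\Lambda^{200}\ge n/K^{1808}$ points.
\end{proof}

\section{Completion of a circular core}\label{sec:completion}

A distance occurs at most $u$ times among $u$ points of a circle. If it is frequent, the rest of $P$ must supply its other occurrences. We show that this cannot happen for almost all chords.

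\begin{proposition}\label{prop:completion}
Let $n$ be large. If a circle $\Gamma$ contains exactly $u\ge n^{0.99}$ points of an $n$-point set $P$, then $P$ has at least $u^2/1000$ rare pairs.
\end{proposition}

Suppose that there are fewer than $u^2/1000$ rare pairs. Take $\Gamma$ to be the unit circle in $\C$, and put $\sigma=n/u\le n^{0.01}$. Note that $P$ has fewer than $n/2$ frequent distances.

\subsection{The core and its distances}

Let $A$ consist of the points of $P\cap\Gamma$ that belong to at most $u/20$ rare pairs. At most $u/25$ points of $P\cap\Gamma$ are excluded, so $|A|\ge0.96u$. Put
\[
 E=AA^{-1}=\{a/a':a,a'\in A\}.
\]
This set contains $1$ and is closed under inversion.

At most $n$ elements $\omega\in\Gamma$ have $|1-\omega|$ frequent. For $a,a'\in A$, at least $u/2$ points $c\in P\cap\Gamma$ form frequent pairs with both $a$ and $a'$. Each gives a different representation $a/a'=(a/c)(c/a')$ as a product of two such elements. Hence $|E|\le2n^2/u\le3\sigma^2|A|$. The Pl\"unnecke--Ruzsa inequality \cite[Section~6.5]{TV} states that $|AA^{-1}|\le L|A|$ implies $|AAA^{-1}|\le L^3|A|$ in an abelian group. Therefore
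\begin{equation}\label{eq:growth}
 |EA|\le27\sigma^6u .
\end{equation}

For nonzero $x,y\in\C$, define
\[
 \Delta(x,y)=\{|x-y\omega|:\omega\in E\}.
\]
We compare these sets by the method of Elekes, Nathanson, and Ruzsa \cite{ENR}. It uses the following form of the Szemer\'edi--Trotter theorem \cite{Sz}: $p$ points and $q$ translates of the graph of a strictly convex or strictly concave function have $O((pq)^{2/3}+p+q)$ incidences.

\begin{lemma}\label{lem:radii}
If the unordered pairs $\{|x|,|y|\}$ and $\{|x'|,|y'|\}$ are different, then
\[
 |\Delta(x,y)\cap\Delta(x',y')|\le n^{3/4}.
\]
\end{lemma}
\begin{proof}
Let $\Phi\subset[0,\pi]$ consist of the angles between $x$ and $y\omega$, and between $x'$ and $y'\omega$, for $\omega\in E$. By the law of cosines, each common distance gives a different solution $(\phi,\psi)\in\Phi^2$ of
\begin{equation}\label{eq:curve}
 \cos\psi=\alpha\cos\phi+\beta,\qquad
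 \alpha=\frac{|x||y|}{|x'||y'|},\quad
 \beta=\frac{|x'|^2+|y'|^2-|x|^2-|y|^2}{2|x'||y'|}.
\end{equation}
Here $\alpha>0$, and the hypothesis says that $(\alpha,\beta)\ne(1,0)$.

Equation \eqref{eq:curve} defines $\psi$ as a continuous function of $\phi$ on a closed interval, possibly empty or a single point. In its interior, $\psi'>0$ and
\[
 (\psi')^2=\frac{\alpha^2(1-c^2)}{1-(\alpha c+\beta)^2},\qquad c=\cos\phi .
\]
This rational function of $c$ is constant only if its denominator vanishes at $c=\pm1$, which would force $(\alpha,\beta)=(1,0)$. Its derivative thus has at most two zeros. Apart from the trivial cases, the curve \eqref{eq:curve} is therefore a union of at most three strictly convex or strictly concave graphs.

Let $\Theta\subset[0,2\pi)$ be the set of arguments of $A$. The numbers $\exp(i\phi)$, $\phi\in\Phi$, lie in four rotated copies of $E$, and $\Phi+\Theta\subset[0,3\pi)$. So $|\Phi+\Theta|\le8|EA|\ll\sigma^6u$ by \eqref{eq:growth}. Suppose that one of the graphs contains $N$ points of $\Phi^2$. Its $|A|^2$ translates by elements of $\Theta^2$ each contain at least $N$ points of $(\Phi+\Theta)^2$. The incidence bound gives
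\[
 Nu^2\ll(\sigma^{12}u^4)^{2/3}+\sigma^{12}u^2 .
\]
Hence $N\ll\sigma^8u^{2/3}+\sigma^{12}\ll n^{0.747}$, and the lemma follows for large $n$.
\end{proof}

\subsection{Locating the remaining points}

Call a nonzero point of $P$ \emph{linked} if it forms frequent pairs with at least half of the points of $A$. Every other nonzero point belongs to at least $|A|/2-1\ge0.47u$ rare pairs. Consequently,
\begin{equation}\label{eq:unlinked}
 \text{at most $u/200$ nonzero points of $P$ are not linked.}
\end{equation}

\begin{lemma}\label{lem:cover}
The linked points lie in a union $x_1E\cup\cdots\cup x_kE$ with $k\le3\sigma$ and all $x_i\ne0$.
\end{lemma}
\begin{proof}
Choose a maximal family of linked points $x_1,\ldots,x_k$ with $x_i/x_j\notin E$ for $i\ne j$. By maximality, the sets $x_iE$ cover the linked points. If $k>3\sigma$, keep only $k_0=\lceil3\sigma\rceil$ members of the family.

Consider the at least $k_0|A|/2$ frequent pairs $(x_i,a)$ with $a\in A$. The quotients $x_i/a$ are distinct, and $|x_i-a|=|x_i/a-1|$. Among the pairs with a given value of $|x_i|$, each distance therefore occurs at most twice. Fix $a_0\in A$. All distances from $x_i$ to $A$ belong to $\Delta(x_i,a_0)$. By Lemma~\ref{lem:radii}, two points $x_i$ of different moduli have at most $n^{3/4}$ of these distances in common. The number of frequent distances is thus at least
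\[
 k_0|A|/4-k_0^2n^{3/4}\ge0.72n-O(n^{0.77})>n/2,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:completion}]
A point of $A$ forms frequent pairs with at least $0.9u$ other points of $A$, so $A$ determines at least $0.45u$ frequent distances. Remove the values $|x_1|,\ldots,|x_k|$ from these, and call the remaining set $D$. Then
\[
 |D|\ge0.4u,\qquad D\subset\Delta(1,1).
\]

We claim that each $x\in P\setminus\Gamma$ belongs to at most $u/100$ pairs with distance in $D$. Suppose first that $x\ne0$. Since $|x|\ne1$, Lemma~\ref{lem:radii} gives $|\Delta(x,x_i)\cap D|\le n^{3/4}$ for each $i$. Each of these distances from $x$ is attained at most twice on $x_iE$. By Lemma~\ref{lem:cover} and \eqref{eq:unlinked}, and allowing for the point $0$, the number of pairs is at most
\[
 6\sigma n^{3/4}+u/200+1\le u/100 .
\]
If $x=0$, no linked point is at a distance in $D$ from $x$, and \eqref{eq:unlinked} suffices.

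At most $(n-u)u/100$ pairs with distance in $D$ therefore have an endpoint outside $\Gamma$. On the other hand, each distance in $D$ occurs at least $n+1$ times in $P$ and at most $u$ times within $\Gamma$. So there are at least $0.4u(n-u+1)$ such pairs, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:structure} with $K=\log n$. In case (i), the pairs counted there are rare. In case (ii), some circle contains $u\ge n/(\log n)^{2000}\ge n^{0.99}$ points, and Proposition~\ref{prop:completion} gives at least $u^2/1000$ rare pairs. In both cases there are at least $n^2/(\log n)^{4001}$ rare pairs when $n$ is large. Each rare distance accounts for at most $n$ of them, which gives the second assertion.
\end{proof}

\end{document}
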